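\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\hE}{\widehat{\mathbf{E}}}
\newcommand{\hP}{\widehat{\mathbf{P}}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Wien}{\operatorname{Wien}}
\newcommand{\sg}{\mathcal{Q}}
\newcommand{\base}{\mathsf{M}}
\newcommand{\gmc}{\mathsf{G}}
\newcommand{\Top}{\mathsf{T}}
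\newcommand{\cell}{\mathcal{C}}
\newcommand{\filt}{\mathscr{F}}
\newcommand{\W}{\mathcal{W}}

\title[Localization of the SHF at strong disorder]{Localization and superdiffusivity of the stochastic heat flow at strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the polymer measure of the critical two-dimensional Stochastic Heat Flow (SHF) concentrates in a single corridor at strong disorder and at large time. For coupling constant $\theta$ and time horizon $t$, two paths drawn independently from the same realization stay within distance $O(e^{-\theta/2})$ of each other for all but a small fraction of the time, uniformly over $te^\theta\geq1$. It follows that, as $te^\theta\to\infty$, the polymer is superdiffusive and the fluctuations of its free energy diverge. The proof uses the conditional Gaussian Multiplicative Chaos structure of Clark and Tsai to find a lattice of independent Gaussian variables inside the SHF.
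\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

The subject of this paper is the geometry of the Stochastic Heat Flow (SHF) when the disorder is strong.
The SHF with coupling constant $\theta\in\R$ arises from $1+2$ dimensional directed polymers in the critical window \cite{CSZ23}, and is characterized by its moments and flow structure \cite{Tsa24}.
It lifts to a random measure $M^\theta_{[0,t]}$ on planar paths, the polymer measure \cite{CM24}.
By scaling, $\theta$ and $t$ matter only through
\[
 T:=te^{\theta}.
\]
For bounded $T$ there is by now a detailed picture, which includes the small-scale structure of the SHF \cite{CSZ25,GT26,GN26} and its renormalized logarithm \cite{KPZ26}.
As $T\to\infty$, the SHF dies out locally.
This was shown for $t\to\infty$ in \cite{CSZ25}, for $\theta\to\infty$ by Clark and Tsai \cite{CT25}, and with an exponential rate in $T$ in \cite{BCT25}.

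These extinction results say how much mass survives, but not where it is.
For a polymer in strong disorder, the prediction \cite{FH91} is that the normalized measure lives in one narrow corridor, and that this corridor wanders farther than a Brownian path.
For lattice polymers, the endpoint is known to have macroscopic atoms \cite{CH02,CSY03} and to lie in one bounded region at a positive density of times \cite{BC20}, and the path is known to overlap one of boundedly many favorite paths at low temperature \cite{Bat21}.
Complete localization in one region was obtained for two integrable models in $1+1$ dimensions \cite{CN16,DZ22}.
We know of no earlier localization result for the SHF.

Here we prove both halves of the prediction for the SHF.
Fix $C_0<\infty$.
Call $(\theta,t,g)$ \textbf{admissible} if $T\geq1$ and $g$ is a probability density on $\R^2$ with
\begin{equation}\label{e.adm}
 g\leq C_0e^{\theta},\qquad \operatorname{supp}g\subset\{|x|\leq C_0\sqrt t\}.
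\end{equation}
For bounded, compactly supported $g$, this covers both $\theta\to\infty$ with $t,g$ fixed and $t\to\infty$ with $\theta,g$ fixed.
The partition function and the normalized polymer measure are
\[
 Z:=\int M^\theta_{[0,t]}(\d\gamma)\,g(\gamma_0),\qquad
 \mu(\d\gamma):=Z^{-1}g(\gamma_0)\,M^\theta_{[0,t]}(\d\gamma).
\]
We have $\E Z=1$, and $Z>0$ a.s.\ by \cite[Corollary~1.3]{CT25}.
Under $\P$, we first sample the SHF and then two independent paths $\gamma,\gamma'$ from $\mu$.

\begin{thm}\label{t.main}
There is $C=C(C_0)$ such that, for all admissible $(\theta,t,g)$ and all $R\geq C$,
\begin{equation}\label{e.main}
 \frac1t\int_0^t\d s\ \P\big[\,|\gamma_s-\gamma'_s|>R\,e^{-\theta/2}\,\big]\leq\frac{C}{(\log\log R)^{1/140}}.
\end{equation}
\end{thm}

Since $\sup_x\mu(|\gamma_s-x|\leq r)\geq\mu^{\otimes2}(|\gamma_s-\gamma'_s|\leq r)$, the theorem says that at most times nearly all of the mass lies in \emph{one} ball of radius $Re^{-\theta/2}$.
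For fixed $\theta$ this radius does not grow with $t$.
For fixed $t$ it shrinks to zero as $\theta\to\infty$.

\subsection{Applications}
In the next two statements, $(\theta,t,g)$ runs through any admissible sequence with $T\to\infty$.
The first says that, on the diffusive scale, the measure collapses to a point at every time, and that this point escapes to infinity.

\begin{cor}\label{c.super}
For all $\delta,H\in(0,\infty)$,
\begin{align}
 \label{e.collapse}
 \sup_{s\in[0,t]}\P\big[\,|\gamma_s-\gamma'_s|>\delta\sqrt t\,\big]&\longrightarrow0,\\
 \label{e.super}
 \P\big[\,|\gamma_t-\gamma_0|\leq H\sqrt t\,\big]&\longrightarrow0.
\end{align}
\end{cor}

\begin{cor}\label{c.fluct}
For every $H<\infty$, $\ \sup_{x\in\R}\P[\,|\log Z-x|\leq H\,]\to0$.
\end{cor}

The superdiffusive scale identified in \cite{BCT25} is a different notion from \eqref{e.super}.
It is the scale over which the unnormalized SHF must be averaged in order to see its mean, while \eqref{e.super} concerns a typical path under $\mu$.

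The proof also needs, and gives, the following bound on the free energy.

\begin{prop}\label{p.free}
There is $C=C(C_0)$ such that $\E\log Z\geq-CT$ for all admissible $(\theta,t,g)$.
\end{prop}

\noindent
Integrability of such logarithms for fixed parameters is due to Nakashima \cite{Nak25}.
A lower bound of the same order for the lattice free energy was proved by Berger and Nakajima \cite{BN26} through percolation.
Our proof is a differential inequality in $\theta$.

One expects power laws in \eqref{e.main} and in both corollaries.
We do not obtain them.
Nor do we prove localization on the scale $e^{-\theta/2}$ at a prescribed time $s$.

\subsection{Black noise, challenges, ideas}
Suppose that $\gamma$ and $\gamma'$ are far apart with positive probability.
Then the region around $\gamma$ competes on equal terms with the rest of space, so $\gamma$ is selected in a way that is sensitive to the noise near it.
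We show that this leaves a trace in that noise which is too large to be accounted for by the number of routes available to $\gamma$.
There are three obstacles.

First, the SHF is a black noise \cite{GT25}, so it has no driving field to perturb.
We use the theorem of \cite{CT25} that $M^{\theta}$ is a Gaussian Multiplicative Chaos (GMC) over $M^{\theta-1}$.
From this GMC we extract one standard Gaussian variable per unit spacetime box, which acts on paths through their collisions with a local copy of the flow.

Second, counting routes requires $\gamma$ to be diffusive, which by \eqref{e.super} it is not.
However, Galilean invariance forces the \emph{difference} $\gamma-\gamma'$ to be diffusive; this observation goes back to \cite{SVBO88,FH91}.
We therefore use boxes that move with $\gamma'$.
When $\gamma'$ is far away, these boxes are independent of the Gaussian variables near $\gamma$.

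Third, dimension two is marginal, and no single scale shows a large trace.
We add $J$ scales in an even statistic of the noise, whose standard deviation is of order $\sqrt J$ and whose response is of order $J$.
This use of a second-order statistic comes from the change-of-measure proofs of strong disorder in \cite{Lac10,BL17,BCT25}.
Those proofs show that $Z$ is small.
To control the normalized measure instead, we test the statistic against a truncated logarithm of the weight of a box and integrate by parts twice.

\subsection*{Outline}
Section~\ref{s.tools} states the results that we quote.
Section~\ref{s.free} proves Proposition~\ref{p.free} and the bound on relative motion.
Section~\ref{s.gauss} constructs the Gaussian variables.
Theorem~\ref{t.main} is proved in Section~\ref{s.sep} and its corollaries in Section~\ref{s.apps}.
A positivity lemma is proved in Appendix~\ref{s.pos}.
Throughout, $c,C\in(0,\infty)$ depend at most on $C_0$ and may change from line to line.

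\section{Background and tools}\label{s.tools}

\subsection{Polymer measure}
Let $\Wien$ be the Wiener measure with Lebesgue-distributed starting point, and let $P_u$ be the heat semigroup on $\R^2$.
We use the following properties.

\begin{enumerate}[label=(M\arabic*),leftmargin=3em]
\item\label{M1}
$M^\theta_I$ is a function of the SHF over the interval $I$, and $\E M^\theta_I=\Wien$.
The endpoint marginal of $\E(M^\theta_{[0,t]})^{\otimes n}$ has density $\sg^{n,\theta}(t,x,x')$.
This is the kernel of a strongly continuous semigroup on $L^2(\R^{2n})$, and it is nondecreasing in $\theta$.
See \cite{GQT21,CM24} and \cite[Sections~3.1--3.2]{CT25}.

\item\label{M2}
Let $I_1,\dots,I_k\subset[0,L]$ be disjoint closed intervals with dyadic endpoints, with $0\in I_1$ and $L\in I_k$.
The measures $M^\theta_{I_i}$ are independent.
The conditional expectation of $M^\theta_{[0,L]}$ given the SHF over these intervals is obtained from $\bigotimes_iM^\theta_{I_i}$ by filling the gaps with unnormalized Brownian bridges \cite[Proposition~2.1]{CT25}.

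\item\label{M3}
The law of the polymer measure is invariant under spacetime translations.
The image of $\lambda M^\theta_{[0,t]}$ under $\gamma\mapsto(\sqrt\lambda\,\gamma_{s/\lambda})_s$ has the law of $M^{\theta-\log\lambda}_{[0,\lambda t]}$ \cite[Theorem~1.2]{CSZ23}.

\item\label{M4}
If $\varphi$ is piecewise linear and $\varphi_0=0$, then $\exp(\int\dot\varphi\cdot\d\gamma-\frac12\int|\dot\varphi|^2)\,M^\theta_{[0,t]}(\d\gamma)$ has the law of the image of $M^\theta_{[0,t]}$ under $\gamma\mapsto\gamma+\varphi$.
\end{enumerate}

\noindent
Property \ref{M4} is Galilean invariance.
On each linear piece, the kernel of the mollified stochastic heat equation has this symmetry exactly, and it converges in law to the SHF \cite{Tsa24}.
The pieces are independent, and the finite-dimensional marginals of $M^\theta$ are products of SHF kernels \cite[Section~2.1]{CT25}, which gives \ref{M4}.

The scaling in \ref{M3} preserves $T$, admissibility and $e^{\theta/2}|\gamma_s-\gamma'_s|$, so we may rescale freely.
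Scaling, monotonicity and the semigroup property also give
\begin{equation}\label{e.norm}
 \|\sg^{n,\theta}(1)\|_{L^2\to L^2}\leq C_n\exp(C_ne^{\theta}),\qquad\theta\in\R.
\end{equation}
The kernel $\sg^{2,\theta}(1)$ dominates the heat kernel.
By \cite[Section~3.1]{CT25}, their difference, integrated against $g_1(x_1)g_2(x_2)\,\d x\,\d x'$, equals
\begin{equation}\label{e.two}
 4\pi\int_{u,u'\geq0,\ u+u'\leq1}\d u\,\d u'\,\langle P_ug_1,P_ug_2\rangle\int_0^\infty\d v\,\frac{(u')^{v-1}e^{\theta v}}{\Gamma(v)}.
\end{equation}
When the inner product is identically $1$, this is
$\Psi(\theta):=4\pi\int_0^\infty e^{\theta v}\,\d v/\Gamma(v+2)$, and
\begin{equation}\label{e.Psi}
 \Psi(\theta)\leq\frac{C}{1+|\theta|}\quad(\theta\leq1),\qquad
 \Psi'(\theta)\geq\frac c{\theta^2}\quad(\theta\leq-1).
\end{equation}

\subsection{Intersection local time}
Let $D(x)$ be the unit disc centered at $x$, and put
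\[
 \tau^\e_{[u,u']}(\gamma,\eta):=\frac1{\pi\e^2|\log\e|^2}\int_u^{u'}\d r\ \mathrm{area}\big(D(\gamma_r/\e)\cap D(\eta_r/\e)\big).
\]
This is a positive semidefinite kernel in $(\gamma,\eta)$.
There is a non-atomic measure $\tau(\gamma,\eta;\d u)$ on $[s,t]$, with mass $\tau_{[u,u']}$ on $[u,u']$, such that for every $r<\infty$
\begin{equation}\label{e.tau}
 \E\int_{|\gamma_s|+|\eta_s|\leq r}(M^\theta_{[s,t]})^{\otimes2}(\d\gamma,\d\eta)\,\sup_{u\in[s,t]}\big|\tau^\e_{[s,u]}-\tau_{[s,u]}\big|\longrightarrow0\quad\text{as }\e\to0.
\end{equation}
See \cite[Theorems~2.9 and~5.12]{CM23} and \cite[Section~2.2, Lemma~A.3]{CT25}.
When several intervals are in use, we define $\tau$ as the pointwise limit along one sequence $\e\to0$ that converges almost everywhere for all of them.
Then $\tau$ is translation invariant, does not depend on the ambient interval, and is carried by the times at which $\gamma_u=\eta_u$.
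We write $\tau(\gamma,\eta)$ for its total mass.

\subsection{GMCs}
The following is \cite[Theorem~1.1, Lemma~2.5 and Section~2.3]{CT25}, which uses the framework of \cite{Sha16}.

\begin{thm}[Clark--Tsai]\label{t.CT}
Let $g\geq0$ be bounded with compact support, and let $\base:=g(\gamma_0)M^\theta_{[0,t]}$.
The kernel $\tau$ defines a positive Hilbert--Schmidt operator $\Top$ on $L^2(\base)$.
Let $u_1,u_2,\ldots\in L^2(\base)$ be determined by the SHF and satisfy $\Top=\sum_iu_i\otimes u_i$.
Let $\xi_i$ be iid $N(0,a)$ and independent of the SHF.
Then the martingale $\base\exp\sum_{i\leq N}(\xi_iu_i-\frac a2u_i^2)$ converges to a limit $\gmc$ that does not depend on the order of the terms.
The measure $\gmc$ has the law of $g(\gamma_0)M^{\theta+a}_{[0,t]}$, and
\begin{equation}\label{e.kahane}
 \E\big[\gmc^{\otimes n}\,\big|\,\mathrm{SHF}\big]=\base^{\otimes n}\exp\Big(a\sum_{i<j}\tau(\gamma^i,\gamma^j)\Big).
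\end{equation}
\end{thm}

\section{Free energy and relative motion}\label{s.free}

\begin{proof}[Proof of Proposition~\ref{p.free}]
Rescale so that $t=1$ and $T=e^\theta\geq1$.
Let $f(\gamma)$ be the multiple of $g(\gamma_0)1_{|\gamma_1|\leq1}$ with $\Wien f=1$, and put $Y_s:=M^s_{[0,1]}f$ for $s\in\R$.
By \eqref{e.adm}, $Z\geq cY_\theta$ and $\|g\|_2\leq Ce^{\theta/2}$.
So \eqref{e.norm}--\eqref{e.Psi} give
\[
 \|Y_s\|_n\leq C_ne^{\theta/2}\exp(C_ne^s),\qquad \Var Y_s\leq\frac{Ce^\theta}{1+|s|}\quad(s\leq1).
\]
Put $m(s):=\E Y_s^{11}$.
Since $x^{11}-1-11(x-1)\leq C(x-1)^2(1+x)^9$ for $x\geq0$, H\"older's inequality gives $m(s)-1\leq C(\Var Y_s)^{9/10}\|1+Y_s\|_{92}^{9.2}$.
Hence
\begin{equation}\label{e.m}
 m(s)\leq1+Ce^{11\theta/2}(1+|s|)^{-9/10}\ \ (s\leq1),\qquad \log m(s)\leq C(1+\theta+e^s)\ \ (s\in\R).
\end{equation}

Fix $\e>0$ and consider $F(s):=-\E\log\frac{Y_s+\e}{1+\e}\geq0$.
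Let $\mu_s$ be the probability measure proportional to $fM^s_{[0,1]}+\e\delta_\dagger$, where $\dagger$ is an extra point with $\tau(\dagger,\cdot)=0$.
Couple $Y_{s+\delta}$ to $Y_s$ by Theorem~\ref{t.CT}.
By \eqref{e.kahane}, the increment is conditionally centered and has conditional variance $(fM^s_{[0,1]})^{\otimes2}(e^{\delta\tau}-1)$.
Its fourth moment is $O(\delta^2)$, because after inclusion--exclusion every remaining term has at least two factors $e^{\delta\tau}-1$.
Taylor's formula now gives
\[
 F(s+\delta)-F(s)=\tfrac\delta2\,\E\,\mu_s^{\otimes2}\tau+O(\delta^{3/2}),
\]
locally uniformly in $s$.
Thus $F$ is locally Lipschitz and $F'=\frac12\E\,\mu_s^{\otimes2}\tau$ a.e.

For $\lambda>0$, Jensen's inequality and \eqref{e.kahane} give
\[
 55\lambda\,\mu_s^{\otimes2}\tau\leq\log\mu_s^{\otimes11}e^{\lambda\sum_{i<j}\tau(\gamma^i,\gamma^j)}
 =\log\frac{\E[(Y_{s+\lambda}+\e)^{11}\,|\,M^s_{[0,1]}]}{(Y_s+\e)^{11}}.
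\]
Take expectations and use $\E(\frac{Y_{s+\lambda}+\e}{1+\e})^{11}\leq m(s+\lambda)$.
We get
\begin{equation}\label{e.ode}
 10\lambda F'(s)\leq F(s)+\log m(s+\lambda).
\end{equation}

For $s\leq0$, choose $\lambda=1+\frac34|s|$.
The integrating factor of \eqref{e.ode} from $s$ to $0$ is $(1+\frac34|s|)^{2/15}$.
Since $F(s)\leq C_\e\Var Y_s=O(1/|s|)$, the boundary term at $-\infty$ vanishes.
By \eqref{e.m} and $\log(1+x)\leq Cx^{0.16}$,
\[
 F(0)\leq Ce^{0.88\theta}\int_{-\infty}^0\d s\,(1+|s|)^{\frac2{15}-1-0.144}\leq Ce^{0.88\theta}.
\]
For $0\leq s\leq\theta$, choose $\lambda=1$.
Then
\[
 F(\theta)\leq e^{\theta/10}\big(F(0)+C+C\theta\big)+Ce^\theta\leq Ce^\theta.
\]
The constant does not depend on $\e$, and we conclude by letting $\e\to0$.
\end{proof}

\begin{lem}\label{l.rel}
For $0\leq s<s'\leq t$, $\ \E|(\gamma_{s'}-\gamma'_{s'})-(\gamma_s-\gamma'_s)|^2\leq4(s'-s)$.
\end{lem}

\begin{proof}
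Let $\Delta,\Delta'$ be one coordinate of $\gamma_{s'}-\gamma_s$ and $\gamma'_{s'}-\gamma'_s$.
By \ref{M4}, the variable $Z\,\mu(e^{h\Delta})e^{-h^2(s'-s)/2}$ has the law of $Z$, and $\log Z$ is integrable.
Hence $\E\log\mu(e^{h\Delta})=h^2(s'-s)/2$.
Adding the identities for $h$ and $-h$ gives
\[
 h^2(s'-s)=\E\log\mu^{\otimes2}\cosh\big(h(\Delta-\Delta')\big)\geq\E\log\Big(1+\frac{h^2}2\mu^{\otimes2}(\Delta-\Delta')^2\Big).
\]
Divide by $h^2$, let $h\to0$ using Fatou's lemma, and sum over the two coordinates.
\end{proof}

\section{Gaussian variables inside the SHF}\label{s.gauss}

Let $K$ be a large power of $2$.
In this section and the next, we rescale so that the horizon is an even integer $L\in[KT,2KT]$.
Then
\begin{equation}\label{e.normal}
 -\log2K\leq\theta\leq-\log K,\qquad -\E\log Z\leq CL/K.
\end{equation}
The constants $c,C$ do not depend on $K$ or $L$.

\subsection{Construction}
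We call the SHF with parameter $\theta-1$ the \textbf{base flow}, and write
\[
 \base:=g(\gamma_0)M^{\theta-1}_{[0,L]},\qquad M_n:=M^{\theta-1}_{[n,n+1]}.
\]
A \textbf{site} is a pair $z=(n,x)\in\{0,\dots,L-1\}\times\Z^2$.
Fix a continuous $\chi\geq0$, supported in the unit disc, with $\sum_{x\in\Z^2}\chi(\cdot-x)^2=1$.
Put
\[
 \tau_z(\gamma,\eta):=\int_{[n,n+1]}\tau(\gamma,\eta;\d u)\,\chi(\gamma_u-x)\chi(\eta_u-x),
\]
so that $\sum_x\tau_{(n,x)}=\tau_{[n,n+1]}$.
For odd $n$, define
\begin{equation}\label{e.A}
 N_z^2:=M_n^{\otimes2}\tau_z,\qquad A_z(\gamma):=\frac1{N_z\vee1}\int M_n(\d\eta)\,\tau_z(\gamma,\eta).
\end{equation}
For even $n$, put $A_z:=0$.
Note that $A_z\geq0$, and that $A_{(n,x)}(\gamma)=0$ unless $\gamma$ comes within distance $1$ of $x$ during $[n,n+1]$.
Write $a_n(\gamma):=\sum_xA_{(n,x)}(\gamma)$.

By Lemma~\ref{l.pos}, the operator $\Top-\sum_zA_z\otimes A_z$ on $L^2(\base)$ is positive.
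It is dominated by $\Top$, so it is Hilbert--Schmidt and can be written as $\sum_iu_i\otimes u_i$.
Apply Theorem~\ref{t.CT} with $a=1$ to the family consisting of the $A_z$ and the $u_i$, with Gaussian variables $\xi_z$ and $\xi'_i$.
This gives a measure $\gmc$ with the law of $g(\gamma_0)M^\theta_{[0,L]}$, and from now on we define $Z$ and $\mu$ from $\gmc$.

For a finite set $F$ of sites, let $\filt^F$ be generated by the base flow, the $\xi'_i$, and the $\xi_z$ with $z\notin F$.
Listing the sites of $F$ first in the martingale shows that
\begin{equation}\label{e.factor}
 \gmc=\exp\Big(\sum_{z\in F}\big(\xi_zA_z-\tfrac12A_z^2\big)\Big)\,\gmc^F,\qquad\text{with $\gmc^F$ being $\filt^F$-measurable.}
\end{equation}

Let $\hP(\d\omega,\d\gamma):=\P(\d\omega)\gmc(\d\gamma)$ be the size-biased law.
Under $\hP$, the path $\gamma$ is a Brownian motion with initial density $g$.
The base flow and $\gamma$ have joint law $\P(\d\omega)\base(\d\gamma)$.
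Given these, the $\xi_z$ are independent $N(A_z(\gamma),1)$, by \eqref{e.factor}.
The law of $(\omega,\gamma)$ under $\P$ has density $1/Z$ with respect to $\hP$.
So \eqref{e.normal} and the entropy inequality give, for any $\Theta(\omega,\gamma)$ with integrable negative part,
\begin{equation}\label{e.entropy}
 \E\,\Theta\leq CL/K+\log\hE\,e^\Theta.
\end{equation}

\subsection{The coupling along a typical path}
The next two lemmas show that, under $\P$, the $a_n$ are neither too small nor too large.
For an interval $I=[n_0,n_1]$, put $a(I):=\sum_{n_0\leq n<n_1}a_n$.

\begin{lem}\label{l.lower}
Partition $[0,L]$ into intervals $I$ of the same even length $|I|\geq K$.
The average over $I$ of $\P[a(I)<|I|/K]$ is at most $CK^{-1/2}$.
\end{lem}

\begin{proof}
We first treat one unit interval, which we translate to $[0,1]$.
Let $Q_x:=x+[0,1)^2$ and $M':=M^\theta_{[0,1]}$.
For a Borel set $V$ of paths, put $V_{xx'}:=V\cap\{\gamma_0\in Q_x,\gamma_1\in Q_{x'}\}$.
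By \eqref{e.norm}, $\|M'(V_{xx'})\|_8\leq C$.
Interpolating with the first moment gives
\begin{equation}\label{e.interp}
 \|M'(V)\|_4\leq C\sum_{x,x'\in\Z^2}\Wien(V_{xx'})^{1/7}.
\end{equation}
Let $V^x$ be the set of paths that come within distance $1$ of $x$.
By \eqref{e.interp} and Gaussian tails,
\[
 \|M'(V^x)\|_4\leq C,\qquad\|M'(V^x\cap\{\gamma_0\in Q_0\})\|_4\leq Ce^{-c|x|^2}.
\]

Let $\hP_0$ be the probability measure $\P(\d\omega)M^{\theta-1}_{[0,1]}(\d\gamma)1_{\gamma_0\in Q_0}$.
Let $N_x,A_x$ be given by \eqref{e.A} on this interval, and let $a:=\sum_xA_x$.
Bounding $\tau$ by $e^\tau$ and using \eqref{e.kahane},
\[
 \E N_0^4\leq\E M'(V^0)^4\leq C,\qquad
 \hE_0A_x^2\leq\E\big[M'(V^x\cap\{\gamma_0\in Q_0\})\,M'(V^x)^2\big]\leq Ce^{-c|x|^2}.
\]
Hence $\hE_0a^2\leq C$.
By translation invariance, \eqref{e.kahane}, \eqref{e.two} and \eqref{e.Psi},
\[
 \E N_0^2=\E\,(M^{\theta-1}_{[0,1]})^{\otimes2}\big(1_{\gamma_0\in Q_0}\,\tau\big)=\Psi'(\theta-1)\geq c(\log K)^{-2}.
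\]
Translation invariance and the Cauchy--Schwarz inequality then give
\[
 \hE_0a=\E\frac{N_0^2}{N_0\vee1}\geq\frac{(\E N_0^2)^2}{\E[N_0^2(N_0\vee1)]}\geq c(\log K)^{-4}.
\]
By the Paley--Zygmund inequality, $\hP_0[a\geq p]\geq p$ for $p:=c(\log K)^{-8}$.

Now apply \ref{M2} to $[0,\frac12]$ and the intervals $[n,n+1]$ with $n$ odd.
It shows that, under $\hP$, the $a_n$ can be generated in order.
The path takes a Brownian step during $[n-1,n]$, and then follows $\P(\d\omega)M_n(\d\gamma)$ started from its current position, with a fresh copy of $M_n$.
After a Brownian step, the position modulo $\Z^2$ has a density bounded below.
So for odd $n$, the conditional probability of $\{a_n\geq p\}$ given the earlier $a$'s is at least $cp$.

Call $I$ bad if it contains fewer than $c_1p|I|$ such $n$.
For small $c_1$, Chernoff's bound shows that $I$ is bad with conditional $\hP$-probability at most $e^{-c_1p|I|}$.
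Take $\Theta:=c_1p|I|\cdot\#\{\text{bad intervals}\}$ in \eqref{e.entropy}, so that $\hE e^\Theta\leq2^{L/|I|}$.
The expected fraction of bad intervals under $\P$ is then at most $C/(Kp)\leq CK^{-1/2}$.
Every other interval has $a(I)\geq c_1p^2|I|\geq|I|/K$.
\end{proof}

During $[n,n+1]$, wait until the path has moved by distance $1$, restart from there, and repeat.
Let $\varrho_n$ be one plus the number of restarts.
Then $|\gamma_u-\gamma_n|\leq\varrho_n$ for $u\in[n,n+1]$.

\begin{lem}\label{l.upper}
We have $\E\sum_n\varrho_n^2\leq CL$ and $\E\sum_na_n^{4/3}\leq CL$.
\end{lem}

\begin{proof}
The Brownian exit time from the unit disc has Laplace transform at most $Ce^{-c\sqrt\lambda}$.
So under $\hP$ the $\varrho_n$ are iid with Gaussian tails, and \eqref{e.entropy} gives the first bound.

Let $\mathcal V(\gamma)$ be the set of sites $(n,x)$ such that $\gamma$ comes within distance $1$ of $x$ during $[n,n+1]$.
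It has at most $C\varrho_n$ sites at time $n$.
It contains a site $(0,x)$ with $|x|\leq C\sqrt L$, and it is connected if sites within distance $3$ are declared adjacent.
There are at most $CL\cdot C^v$ sets of size $v$ with the last two properties.
Since $\E e^{\xi_z^2/4}=\sqrt2$, summing over such sets $\mathcal V$ gives, for large $C'$,
\[
 \E\exp\sup_{\mathcal V}\Big(\tfrac14\sum_{z\in\mathcal V}\xi_z^2-C'|\mathcal V|\Big)\leq CL.
\]
This is the usual bound for greedy lattice animals \cite{CGGK93}.
It implies $\E\sum_{z\in\mathcal V(\gamma)}\xi_z^2\leq CL$.

Next, take
\[
 \Theta:=\sum_z\big(\tfrac12A_z^2-\xi_zA_z\big)\geq\tfrac14\sum_zA_z^2-\sum_{z\in\mathcal V(\gamma)}\xi_z^2.
\]
Under $\hP$ the $\xi_z$ are conditionally $N(A_z,1)$, so $\hE e^\Theta=1$.
Thus \eqref{e.entropy} gives $\E\sum_zA_z^2\leq CL$.
Finally, $a_n^2\leq C\varrho_n\sum_xA_{(n,x)}^2$, and Young's inequality gives $a_n^{4/3}\leq C(\varrho_n^2+\sum_xA_{(n,x)}^2)$.
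\end{proof}

\section{Separated paths, proof of Theorem~\ref{t.main}}\label{s.sep}

We keep the normalization \eqref{e.normal}.
Take an even integer $J\geq2^{K^{70}}$, and set
\begin{equation}\label{e.param}
 k_1:=K^6,\quad y:=K^{51},\quad U:=K^{68},\quad k_2:=2^{8U},\quad \ell:=4^J,\quad\Lambda:=\ell^2.
\end{equation}
Most of this section is devoted to excluding one wide range of distances.

\begin{prop}\label{p.gap}
If $\Lambda$ divides $L$, then
\[
 \frac1L\int_0^L\d s\ \P\big[\Lambda^3<|\gamma_s-\gamma'_s|\leq e^\ell\big]\leq CK^{-1/2}.
\]
\end{prop}

\subsection{Moving boxes}
Split $[0,L]$ into \textbf{periods} of length $\Lambda$.
For $J/2<j\leq J$, split each period into \textbf{$j$-intervals} of length $4^j$.
The $J$-intervals are called \textbf{windows}, so a period has $\ell$ windows.
We say that a site $(n,x)$ lies over $[n_0,n_1]$ if $n_0\leq n<n_1$.
Put $\kappa_j:=4^{j-J}$ and $\W:=J\ell/2$.
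For a fixed period and a function $f$ of its intervals, define the average
\[
 \langle f\rangle:=\frac1\W\sum_{J/2<j\leq J}\kappa_j\sum_{j\text{-intervals }I}f(I).
\]

Let $o$ be uniform on $\{0,\dots,\Lambda^2-1\}^2$ and independent of everything else.
An \textbf{$r$-square} is a set $o+r(x+[0,1)^2)$ with $x\in\Z^2$.
We use only powers of two $r\leq\Lambda^2$, so these grids are nested.
The $\Lambda^2$-squares are called \textbf{cells}.

Given a path $\eta$, the \textbf{relative position} of a site $(n,x)$ is $x-\lfloor\eta_n\rfloor$.
A \textbf{$j$-box} consists of the sites over a given $j$-interval whose relative position lies in a given $k_12^j$-square.
A \textbf{block} consists of the sites over a given window whose relative position lies in a given $k_22^J$-square.
Each box is contained in one block.

For a $j$-box $b$, put $\kappa_b:=\kappa_j$.
Let $e_b$ be the function on sites that equals $1/(k_14^j)$ on the left half of $b$, equals $-1/(k_14^j)$ on the right half, and vanishes elsewhere.
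These Haar functions are orthonormal, across all $j$.
Define
\[
 A_b(\gamma):=\sum_ze_b(z)A_z(\gamma).
\]

Write $\zeta_n:=\lfloor\gamma_n\rfloor-\lfloor\eta_n\rfloor$.
For a $j$-interval $I=[n_0,n_1]$, put $\Delta_I:=2^{-j}|\zeta_{n_1}-\zeta_{n_0}|$, and let $b(I)$ be the $j$-box that contains the site $(n_0,\lfloor\gamma_{n_0}\rfloor)$.
If $I$ is a window, let $B(I)$ be the block that contains this site.
We call the blocks $B(I)$ the \textbf{home blocks} of $\gamma$.

The pair $(\gamma,\eta)$ is \textbf{good} on a period if the following hold there.
\begin{enumerate}[label=(G\arabic*),leftmargin=3em]
\item\label{G1} $\big\langle1\{|A_{b(I)}|\geq1/(2Kk_1)\}\big\rangle\geq\frac12$.
\item\label{G2} $\sum_na_n^{4/3}\leq K\Lambda$.
\item\label{G3} The sum of $A_z(\gamma)$ over sites outside the home blocks is at most $Kk_2^{-1/4}\Lambda$.
\item\label{G4} $\langle\Delta_I\rangle\leq K$, and $\sum_{\text{windows }I}\Delta_I\leq K\ell$.
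\item\label{G5} The path $\gamma$ stays in one cell, at distance more than $2$ from its boundary.
\end{enumerate}
Given the two paths, these conditions involve only the base flow and $o$.
They do not involve the $\xi_z$.

\begin{lem}\label{l.good}
The average over periods of $\P[(\gamma,\gamma')\text{ is not good}]$ is at most $CK^{-1/2}$.
\end{lem}

\begin{proof}
All estimates below are averaged over time.
By Lemmas~\ref{l.upper} and~\ref{l.rel} and Markov's inequality, \ref{G2} and \ref{G4} fail with probability at most $C/K$.
The expected oscillation of $\gamma$ over a period is at most $C\Lambda$.
Averaging over $o$ shows that \ref{G5} fails with probability at most $C/\Lambda$.

Take a $j$-interval $I=[n_0,n_1]$ and $n_0\leq n<n_1$.
Every site $(n,x)$ with $A_{(n,x)}>0$ has relative position within $|\zeta_n-\zeta_{n_0}|+\varrho_n+3$ of $\zeta_{n_0}$.
By Lemmas~\ref{l.rel} and~\ref{l.upper}, this radius has mean at most $C2^j$.
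Call such a site stray if it lies outside the half of $b(I)$ that contains $(n_0,\lfloor\gamma_{n_0}\rfloor)$.
Averaging over $o$, the probability that there is a stray site at time $n$ is at most $C/k_1$.
By H\"older's inequality and Lemma~\ref{l.upper}, the sum $a^*(I)$ of $A_z$ over the stray sites has mean at most $Ck_1^{-1/4}|I|$.
The same argument for home blocks, with $k_2$ in place of $k_1$, shows that \ref{G3} fails with probability at most $C/K$.

Finally, $|A_{b(I)}|\geq(a(I)-2a^*(I))/(k_1|I|)$.
This is at least $1/(2Kk_1)$ unless $a(I)<|I|/K$ or $a^*(I)>|I|/(4K)$.
Both events have probability at most $CK^{-1/2}$, by Lemma~\ref{l.lower} and the choice of $k_1$.
Markov's inequality gives \ref{G1}.
\end{proof}

\subsection{One cell against the outside}
Condition on $o$, and fix a period and a cell $\cell$.
Let $F$ be the set of sites $(n,x)$ over the period with $x\in\cell$.
Let $O$ be the set of paths that stay at distance more than $1$ from $\cell$ during the period.
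For $z\in F$, the function $A_z$ vanishes on $O$.
So by \eqref{e.factor}, the restriction of $\gmc$ to $O$ is $\filt^F$-measurable.

Sample $\eta$ from this restriction, normalized, and use it to define the boxes.
Let $\filt$ be generated by $\filt^F$, $o$ and $\eta$.
Given $\filt$, the variables $(\xi_z)_{z\in F}$ are still iid standard Gaussian.

Let $H$ be the set of paths $\gamma$ that stay in $\cell$ during the period and for which $(\gamma,\eta)$ is good.
This set is $\filt$-measurable.
Define
\[
 \nu:=\frac{\gmc|_H+\gmc(O)\,\delta_\dagger}{\gmc(H)+\gmc(O)},\qquad\pi:=\nu(H),
\]
where $\dagger$ is an extra point at which every $A_z$ vanishes.
Let $\iota$ be the indicator that $\eta$ is within distance $2e^\ell$ of $\cell$ at the start of the period.
If $\gmc(O)=0$, put $\iota:=0$.
For a quantity $f$ built from these objects, write
\[
 \EE f:=\frac\Lambda L\sum_{\text{periods}}\E\sum_{\cell}\iota\,f.
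\]

\begin{lem}\label{l.cell}
We have $\EE\,\pi\leq1$ and $\EE\,1\leq Ce^{2\ell}$.
The quantity in Proposition~\ref{p.gap} is at most $\EE[\pi(1-\pi)]+CK^{-1/2}$.
\end{lem}

\begin{proof}
Let $Z_\cell$ be the $\gmc$-mass of the paths that satisfy \ref{G5} with the cell $\cell$.
Then $\gmc(H)\leq Z_\cell$ and $\gmc(O)\geq\sum_{\cell'\neq\cell}Z_{\cell'}$.
Hence $\pi\leq Z_\cell/\sum_{\cell'}Z_{\cell'}$, which gives the first bound.

For the second, split the cells according to the size of $\mu(O)$.
If $\mu(O)\geq\frac12$, the law of $\eta$ is at most $2\mu$.
A point is within distance $2e^\ell$ of at most $Ce^{2\ell}$ cells, so these cells contribute at most $Ce^{2\ell}$.
The number of cells with $\mu(O)<\frac12$ is at most twice the $\mu$-mean number of cells that the path approaches within distance $1$.
By Lemma~\ref{l.upper}, the latter has average expectation at most $C$.

For the last claim, suppose that $\Lambda^3<|\gamma_s-\gamma'_s|\leq e^\ell$ for some $s$ in the period.
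By Lemmas~\ref{l.upper} and~\ref{l.good}, at a cost of $CK^{-1/2}$ we may assume that $(\gamma,\gamma')$ is good and that both paths oscillate by at most $\Lambda^2$ over the period.
Let $\cell$ be the cell of $\gamma$.
Then $\gamma'\in O$, and taking $\eta=\gamma'$ we have $\iota=1$ and $\gamma\in H$.
The average probability that this happens for some cell is at most
\[
 \EE\big[\gmc(O)\gmc(H)/Z^2\big]\leq\EE[\pi(1-\pi)].\qedhere
\]
\end{proof}

\subsection{Integration by parts}
From now on, replace each $\xi_z$ with $z\notin F$ by a fresh independent copy when forming the variables
\[
 X_b:=\sum_ze_b(z)\xi_z.
\]
Given $\filt$, the $X_b$ are then iid standard Gaussian.
Write $\partial_b$ for the derivative in the direction $e_b$.
By \ref{G5}, $A_z=0$ on $H$ for every site $z\notin F$ over the period, and by \ref{G2} the remaining $A_z$ are bounded on $H$.
So \eqref{e.factor} gives, for bounded $\filt$-measurable $f$,
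\begin{equation}\label{e.deriv}
 \partial_b\,\nu(f)=\Cov_\nu(f,A_b).
\end{equation}

Let $\psi(x):=(1+x^2)^{-1/2}$ and $\phi(x):=x\psi(x)-\psi'(x)$.
The function $\phi$ is bounded, and $x\phi(x)-\phi'(x)$ is Lipschitz with Gaussian mean zero.
For a block $B$, define
\begin{equation}\label{e.S}
 S_B:=\sum_{b\subset B}\kappa_b\big(X_b\phi(X_b)-\phi'(X_b)\big),\qquad
 \sigma^2:=\sum_{b\subset B}\kappa_b^2=\frac J2\Big(\frac{k_2}{k_1}\Big)^2.
\end{equation}
Given $\filt$, the $S_B$ are independent, and Gaussian concentration gives $\E[e^{|S_B|/\sigma}\,|\,\filt]\leq C$.

Let $H_B\subset H$ consist of the paths that have $B$ as a home block.
Only finitely many $H_B$ are nonempty.
Put
\[
 w_B:=\nu(H_B)\leq\pi,\qquad v_B:=-\log(1-w_B),\qquad\Phi(v):=\int_0^v\d v'\,(1-v'/U)_+.
\]
Since $\Phi(v)\leq v\wedge(U/2)$, we have
\begin{equation}\label{e.Phi}
 0\leq\Phi(v_B)\leq Uw_B.
\end{equation}
Finally, let $\bar A_b:=(A_b\wedge y)\vee(-y)$.
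We write $\nu(f;E):=\nu(f1_E)$.

\begin{lem}\label{l.ibp}
For every block $B$,
\[
 \E\big[S_B\Phi(v_B)\,\big|\,\filt\big]\geq\sum_{b\subset B}\kappa_b\,\E\big[(1-\pi)\,\psi(X_b)\,\nu(\bar A_b^2;H_B)-C\,r_b\,\big|\,\filt\big],
\]
where
\[
 r_b:=\frac yU\,\nu(|A_b|;H_B)+\nu(|A_b-\bar A_b|;H_B)+ye^U\nu(|A_b|;H_B^c).
\]
\end{lem}

\begin{proof}
All expectations are conditional on $\filt$, and we write $w=w_B$, $v=v_B$.
Gaussian integration by parts gives
\[
 \E[S_B\Phi(v)]=\sum_{b\subset B}\kappa_b\,\E[\phi(X_b)\Phi'(v)\,\partial_bv].
\]
By \eqref{e.deriv},
\begin{equation}\label{e.dv}
 \partial_bv=\nu(A_b;H_B)-\frac w{1-w}\,\nu(A_b;H_B^c).
\end{equation}
Both $\Phi'$ and $\Phi''$ vanish for $v>U$, and $w/(1-w)\leq e^U$ for $v\leq U$.
As $\phi$ is bounded, we may replace $\partial_bv$ by $\nu(\bar A_b;H_B)$ at a cost of $Cr_b$.
A second integration by parts, using $\phi=x\psi-\psi'$, gives
\begin{multline*}
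 \E\big[\phi(X_b)\Phi'(v)\nu(\bar A_b;H_B)\big]\\
 =\E\Big[\psi(X_b)\Big(\Phi'(v)\Cov_\nu(\bar A_b1_{H_B},A_b)+\Phi''(v)\,\partial_bv\ \nu(\bar A_b;H_B)\Big)\Big].
\end{multline*}
The term with $\Phi''$ is at most $r_b$ in absolute value, by \eqref{e.dv}, $|\Phi''|\leq1/U$ and $|\bar A_b|\leq y$.

Since $\bar A_b$ is a nondecreasing function of $A_b$, the two are positively correlated under $\nu(\cdot\,|\,H_B)$.
That is, $\nu(\bar A_b;H_B)\,\nu(A_b;H_B)\leq w\,\nu(\bar A_bA_b;H_B)$.
Together with $\bar A_bA_b\geq\bar A_b^2$, this gives
\[
 \Cov_\nu(\bar A_b1_{H_B},A_b)\geq(1-w)\,\nu(\bar A_b^2;H_B)-y\,\nu(|A_b|;H_B^c).
\]
To conclude, note that
\[
 \Phi'(v)(1-w)\geq e^{-v}-\frac{ve^{-v}}U\geq1-\pi-\frac1U,\qquad\frac1U\,\nu(\bar A_b^2;H_B)\leq r_b.\qedhere
\]
\end{proof}

\subsection{Counting routes, proof of Proposition~\ref{p.gap}}
We estimate
\[
 \Xi:=\frac1\W\,\EE\sum_BS_B\Phi(v_B)
\]
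from both sides, where the sum is over the blocks of the period.

We start with a union bound.
Let $Y_{i,x}$, for $i\leq n$ and $x\in\Z^2$, be independent with $\E e^{Y_{i,x}}\leq C$, and let $D\subset\Z^2$ be finite.
Summing over sequences shows that, for a suitable $C'$,
\[
 \E\exp\sup_{x_1\in D,\ x_2,\dots,x_n\in\Z^2}\Big(\sum_iY_{i,x_i}-C'n-\sum_{i<n}|x_{i+1}-x_i|\Big)\leq|D|.
\]
Apply this, given $\filt$, to the variables $|S_B|/\sigma$, and for each $j$ to the variables $X_b^2/4$ of the $j$-boxes.
A path in $H$ starts the period in $\cell$, so it has at most $\Lambda^4$ possible first boxes.
Its box index moves by at most $C(1+\Delta_I)$ across $I$, and so does its block index when $I$ is a window.
Using \ref{G4}, we obtain variables $\Gamma$ and $\Gamma_j$ with
\[
 \E[e^\Gamma\,|\,\filt]\leq\Lambda^4,\qquad\E[e^{\Gamma_j}\,|\,\filt]\leq\Lambda^4,
\]
such that every $\gamma\in H$ satisfies
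\begin{equation}\label{e.greedy}
 \sum_{\text{windows }I}|S_{B(I)}|\leq\sigma\,(CK\ell+\Gamma),\qquad
 \langle X_{b(I)}^2\rangle\leq CK+\frac4\W\sum_j\kappa_j\Gamma_j.
\end{equation}
Let $\mathcal E:=\{\max_j\Gamma_j\leq4\ell\}$.
Since $\iota$ is $\filt$-measurable, Lemma~\ref{l.cell} gives
\begin{equation}\label{e.palm}
 \EE[\pi\Gamma]\leq3\ell\,\EE\,\pi+\EE\,e^{\Gamma-3\ell}\leq C\ell,\qquad
 \EE\,1_{\mathcal E^c}\leq CJ\Lambda^4e^{-2\ell}\leq e^{-\ell}.
\end{equation}

\smallskip\noindent\emph{Upper bound.}
By \eqref{e.Phi}, we have $\sum_BS_B\Phi(v_B)\leq U\nu(\sum_I|S_{B(I)}|;H)$, with $I$ running over the windows.
So \eqref{e.greedy}, \eqref{e.palm}, \eqref{e.S} and \eqref{e.param} give
\begin{equation}\label{e.up}
 \Xi\leq\frac{CUK\sigma\ell}\W\leq\frac{CUKk_2}{\sqrt J}\leq K^{-16}.
\end{equation}

\smallskip\noindent\emph{Error terms.}
Take $\gamma\in H$.
For a $j$-interval $I$, the sum of $|A_b|$ over the $j$-boxes over $I$ is at most $a(I)/|I|$.
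By \ref{G2} and Jensen's inequality,
\[
 \sum_b\kappa_b|A_b|\leq K\W,\qquad\sum_b\kappa_b|A_b-\bar A_b|\leq y^{-1/3}\sum_b\kappa_b|A_b|^{4/3}\leq Ky^{-1/3}\W.
\]
Since $\kappa_b|e_b|\leq1/\ell$, condition \ref{G3} gives
\begin{equation}\label{e.stray}
 \sum_{b\text{ outside the home blocks}}\kappa_b|A_b|\leq Kk_2^{-1/4}\W.
\end{equation}
With $\EE\,\pi\leq1$ and \eqref{e.param}, these bounds yield
\begin{equation}\label{e.err}
 \frac1\W\,\EE\sum_b\kappa_br_b\leq\frac{yK}U+Ky^{-1/3}+ye^UKk_2^{-1/4}\leq3K^{-16}.
\end{equation}

\smallskip\noindent\emph{Main term.}
For $\gamma\in H$, keep only the boxes $b(I)$.
By \eqref{e.stray} and $\bar A_b^2\leq y|A_b|$,
\[
 \frac1\W\sum_{b\text{ in the home blocks}}\kappa_b\,\psi(X_b)\bar A_b^2\geq\big\langle\psi(X_{b(I)})\bar A_{b(I)}^2\big\rangle-yKk_2^{-1/4}.
\]
On $\mathcal E$, \eqref{e.greedy} gives $\langle X_{b(I)}^2\rangle\leq CK$.
So $\psi(X_{b(I)})\geq cK^{-1/2}$ outside a set of intervals of $\langle\cdot\rangle$-weight $\frac14$.
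Combined with \ref{G1}, this gives
\[
 \big\langle\psi(X_{b(I)})\bar A_{b(I)}^2\big\rangle\geq cK^{-1/2}(Kk_1)^{-2}\geq cK^{-15}\quad\text{on }\mathcal E.
\]

Now sum Lemma~\ref{l.ibp} over the blocks, and use \eqref{e.palm} and \eqref{e.err}.
We find
\[
 \Xi\geq cK^{-15}\big(\EE[\pi(1-\pi)]-e^{-\ell}\big)-CK^{-16}.
\]
Comparing with \eqref{e.up} gives $\EE[\pi(1-\pi)]\leq C/K$.
By Lemma~\ref{l.cell}, this proves Proposition~\ref{p.gap}.\qed

\subsection{Proof of Theorem~\ref{t.main}}
We claim that, for all admissible $(\theta,t,g)$ and all large $R$,
\begin{equation}\label{e.range}
 \frac1t\int_0^t\d s\ \P\big[R<e^{\theta/2}|\gamma_s-\gamma'_s|\leq\exp(R^{1/7})\big]\leq C(\log\log R)^{-1/140}.
\end{equation}
By \eqref{e.adm} and Lemma~\ref{l.rel}, $\E|\gamma_s-\gamma'_s|^2\leq Ct$.
If $T<R$, Chebyshev's inequality bounds the left side of \eqref{e.range} by $CT/R^2\leq C/R$.

Suppose that $T\geq R$.
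Let $J$ be the largest even integer with $2^{12J}\leq R$, and let $K$ be the largest power of $2$ with $2^{K^{70}}\leq J$.
Then $\Lambda^3\leq R$, $\ell\geq cR^{1/6}$ and $K\geq c(\log\log R)^{1/70}$.
Since $T\geq\Lambda$, we can rescale the horizon to a multiple $L$ of $\Lambda$ in $[KT,2KT]$.
After this rescaling, $1\leq e^{-\theta/2}\leq\sqrt{2K}$.
So the event in \eqref{e.range} implies $\Lambda^3<|\gamma_s-\gamma'_s|\leq e^\ell$, and Proposition~\ref{p.gap} gives \eqref{e.range}.

Apply \eqref{e.range} to $R_0:=R$ and $R_{i+1}:=\exp(R_i^{1/7})$.
These ranges cover $(R,\infty)$.
The sequence $\log\log R_i$ at least doubles at each step, so the sum of the bounds is at most $C(\log\log R)^{-1/140}$.\qed

\section{Applications, proof of Corollaries~\ref{c.super}--\ref{c.fluct}}\label{s.apps}

Rescale so that $t=1$ and $T=e^\theta$.

\begin{proof}[Proof of \eqref{e.collapse}]
Take $\e\in(0,1)$ and an interval $I\subset[0,1]$ of length $\e$ that contains $s$.
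For $s'\in I$, Lemma~\ref{l.rel} gives
\[
 \P[|\gamma_s-\gamma'_s|>\delta]\leq\P[|\gamma_{s'}-\gamma'_{s'}|>\delta/2]+16\e/\delta^2.
\]
Average over $s'\in I$ and apply Theorem~\ref{t.main} with $R=\delta\sqrt T/2$.
Then let $T\to\infty$ and $\e\to0$.
\end{proof}

Let $\Delta$ be the first coordinate of $\gamma_1-\gamma_0$.
For $h\in\R$, put
\[
 Z_h:=Z\,\mu(e^{h\Delta-h^2/2}),\qquad\mu_h:=(Z/Z_h)\,e^{h\Delta-h^2/2}\mu.
\]
By \ref{M4}, the pair formed by $Z_h$ and the $\mu_h$-law of $\Delta-h$ has a distribution that does not depend on $h$.
We also use the following consequence of Markov's inequality.
If $N\geq6/p$ events each have probability at least $p$, then with probability at least $p/2$ three of them occur.
Below, constants may depend on $H$ and $p$, but not on $T$.

\begin{proof}[Proof of \eqref{e.super}]
We prove the stronger statement $\P[|\Delta|\leq H]\to0$.
Suppose instead that this probability is at least $2p>0$ along a subsequence.
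Then each of the events
\[
 E_h:=\{\mu_h(|\Delta-h|\leq H)\geq p\},\qquad h\in\{3H,6H,\dots,3NH\},\quad N:=\lceil6/p\rceil,
\]
has probability at least $p$.
So with probability at least $p/2$, there are $h\neq h'$ such that $E_h$ and $E_{h'}$ occur and $Z_h\leq Z_{h'}$.
In that case,
\[
 \mu_h(|\Delta-h'|\leq H)=\frac{Z_{h'}}{Z_h}\,\mu_{h'}\Big(e^{(h-h')\Delta+(h'^2-h^2)/2};\ |\Delta-h'|\leq H\Big)\geq c.
\]
Hence two independent samples $\Delta,\Delta'$ from $\mu_h$ differ by at least $H$ with probability at least $cp$.
Summing over $h$ and using the invariance gives $N\,\P[|\Delta-\Delta'|\geq H]\geq cp^2/2$.
This contradicts \eqref{e.collapse} at $s=0$ and $s=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.fluct}]
Suppose that $\P[|\log Z-x|\leq H]\geq p>0$ along a subsequence, where $x$ may vary.
The same then holds for $\log Z_h$ with $h\in\{1,\dots,N\}$ and $N:=\lceil6/p\rceil$.
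With probability at least $p/2$, the inequality $|\log Z_h-x|\leq H$ holds at three values $h_-<h<h_+$.
In that case,
\[
 \mu_h\big(e^{(h_\pm-h)\Delta}\big)=\frac{Z_{h_\pm}}{Z_h}\,e^{(h_\pm^2-h^2)/2}\leq C.
\]
So $\mu_h(|\Delta-h|\leq C')\geq\frac12$ for a constant $C'$.
Summing over $h$ gives $N\,\P[|\Delta|\leq C']\geq p/4$, which contradicts the previous proof.
\end{proof}

\appendix

\section{Positivity of the localized kernels}\label{s.pos}

The measures $\base$ and $M_n$ may be mutually singular on paths over $[n,n+1]$; see \cite[Remark~2.4]{CT25}.
We therefore need positivity of $\tau_z$ with respect to their sum.
The argument adapts \cite[Lemmas~4.2 and~A.3]{CT25}.

\begin{lem}\label{l.pos}
Almost surely, $\sum_zA_z\otimes A_z\leq\Top$ as quadratic forms on $L^2(\base)$.
\end{lem}

\begin{proof}
Fix $n$ and $r<\infty$.
Let $m$ be the time-$[n,n+1]$ marginal of $\base$, and let $\lambda$ be the restriction of $m+M_n$ to the paths with $|\gamma_n|\leq r$.
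We claim that
\begin{equation}\label{e.mixed}
 \E\int\lambda^{\otimes2}(\d\gamma,\d\eta)\sup_{u\in[n,n+1]}\big|\tau^\e_{[n,u]}-\tau_{[n,u]}\big|\longrightarrow0.
\end{equation}
For the part $m^{\otimes2}$, this is \eqref{e.tau} on $[0,L]$.
For $M_n^{\otimes2}$, it is \eqref{e.tau} on $[n,n+1]$.
By \ref{M2}, the conditional expectation of $m$ given the base flow over $[n,n+1]$ is $(P_ng)(\gamma_n)M_n$.
Since $P_ng$ is bounded, the two mixed parts reduce to the part $M_n^{\otimes2}$.

Along a subsequence, the integral in \eqref{e.mixed} tends to $0$ almost surely.
Each $\tau^\e_{[u,u']}$ is positive semidefinite.
Hence $\rho^{\otimes2}\tau_{[u,u']}\geq0$ for all $n\leq u<u'\leq n+1$ and all signed measures $\rho$ with bounded density with respect to $\lambda$.
Apply this with $\chi(\gamma_u-x)\rho(\d\gamma)$ in place of $\rho$, sum over the intervals $[u,u']$ of a partition of $[n,n+1]$, and let the mesh tend to $0$.
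Dominated convergence gives $\rho^{\otimes2}\tau_z\geq0$ for $z=(n,x)$.

Let $f$ be a bounded function of the path.
Apply the Cauchy--Schwarz inequality for this positive form to $M_n$ and the marginal of $f\base$, both restricted to $|\gamma_n|\leq r$, and let $r\to\infty$.
The limit is justified by dominated convergence, since $\tau_z$ is integrable for $\base^{\otimes2}$, $\base\otimes M_n$ and $M_n^{\otimes2}$ by \eqref{e.kahane} and \eqref{e.two}.
For odd $n$ we obtain
\[
 \big(\base(fA_z)\big)^2\leq\frac{N_z^2}{(N_z\vee1)^2}\,(f\base)^{\otimes2}\tau_z\leq(f\base)^{\otimes2}\tau_z.
\]
For even $n$, the left side is zero and the right side is nonnegative.
Summing over $z$ gives $\sum_z(\base(fA_z))^2\leq\langle f,\Top f\rangle_{L^2(\base)}$.
As $\Top$ is bounded, this shows that $A_z\in L^2(\base)$, and the inequality extends to all $f\in L^2(\base)$.
\end{proof}

\begin{thebibliography}{CGGK93}

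\bibitem[Bat21]{Bat21}
E.~Bates.
Full-path localization of directed polymers.
\emph{Electron. J. Probab.} 26, 2021.

\bibitem[BC20]{BC20}
E.~Bates and S.~Chatterjee.
The endpoint distribution of directed polymers.
\emph{Ann. Probab.} 48:817--871, 2020.

\bibitem[BCC$^+$26]{KPZ26}
Q.~Berger, F.~Caravenna, J.~Clark, A.~Dunlap, Y.~Gu, Z.~Liu, S.~Nakajima, R.~Sun, L.-C.~Tsai, Z.~Xie, and N.~Zygouras.
The Critical 2D KPZ Process.
arXiv:2610.31614, 2026.

\bibitem[BCT25]{BCT25}
Q.~Berger, F.~Caravenna, and N.~Turchi.
Strong disorder for Stochastic Heat Flow and 2D directed polymers.
arXiv:2508.02478, 2025.

\bibitem[BL17]{BL17}
Q.~Berger and H.~Lacoin.
The high-temperature behavior for the directed polymer in dimension $1+2$.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53:430--450, 2017.

\bibitem[BN26]{BN26}
Q.~Berger and S.~Nakajima.
Sharp behavior of the free energy for the two-dimensional directed polymer model.
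arXiv:2605.30707, 2026.

\bibitem[CGGK93]{CGGK93}
J.~T.~Cox, A.~Gandolfi, P.~S.~Griffin, and H.~Kesten.
Greedy lattice animals I: upper bounds.
\emph{Ann. Appl. Probab.} 3:1151--1169, 1993.

\bibitem[CH02]{CH02}
P.~Carmona and Y.~Hu.
On the partition function of a directed polymer in a Gaussian random environment.
\emph{Probab. Theory Related Fields} 124:431--457, 2002.

\bibitem[CM23]{CM23}
J.~Clark and B.~Mian.
On planar Brownian motion singularly tilted through a point potential.
arXiv preprint, 2023.

\bibitem[CM24]{CM24}
J.~Clark and B.~Mian.
Continuum polymer measures corresponding to the critical 2d stochastic heat flow.
arXiv preprint, 2024.

\bibitem[CN16]{CN16}
F.~Comets and V.-L.~Nguyen.
Localization in log-gamma polymers with boundaries.
\emph{Probab. Theory Related Fields} 166:429--461, 2016.

\bibitem[CSY03]{CSY03}
F.~Comets, T.~Shiga, and N.~Yoshida.
Directed polymers in a random environment: path localization and strong disorder.
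\emph{Bernoulli} 9:705--723, 2003.

\bibitem[CSZ23]{CSZ23}
F.~Caravenna, R.~Sun, and N.~Zygouras.
The critical 2d Stochastic Heat Flow.
\emph{Invent. Math.} 233:325--460, 2023.

\bibitem[CSZ25]{CSZ25}
F.~Caravenna, R.~Sun, and N.~Zygouras.
Singularity and regularity of the critical 2D Stochastic Heat Flow.
arXiv preprint, 2025.

\bibitem[CT25]{CT25}
J.~Clark and L.-C.~Tsai.
Conditional GMC within the stochastic heat flow.
arXiv preprint, July 2025.

\bibitem[DZ22]{DZ22}
S.~Das and W.~Zhu.
Localization of the continuum directed random polymer.
arXiv:2203.03607, 2022.

\bibitem[FH91]{FH91}
D.~S.~Fisher and D.~A.~Huse.
Directed paths in a random potential.
\emph{Phys. Rev. B} 43:10728--10742, 1991.

\bibitem[GN26]{GN26}
S.~Ganguly and K.~Nam.
Logarithmic intermittency of the critical 2D SHF.
arXiv:2608.12270, 2026.

\bibitem[GQT21]{GQT21}
Y.~Gu, J.~Quastel, and L.-C.~Tsai.
Moments of the 2D SHE at criticality.
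\emph{Probab. Math. Phys.} 2:179--219, 2021.

\bibitem[GT25]{GT25}
Y.~Gu and L.-C.~Tsai.
Stochastic heat flow is a black noise.
arXiv preprint, 2025.

\bibitem[GT26]{GT26}
Y.~Gu and L.-C.~Tsai.
Log log fluctuations of the stochastic heat flow.
arXiv:2603.03246, 2026.

\bibitem[Lac10]{Lac10}
H.~Lacoin.
New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$.
\emph{Comm. Math. Phys.} 294:471--503, 2010.

\bibitem[Nak25]{Nak25}
M.~Nakashima.
An upper bound for the lower tail of the mass of balls under the critical 2d stochastic heat flow.
arXiv:2507.18080, 2025.

\bibitem[Sha16]{Sha16}
A.~Shamov.
On Gaussian multiplicative chaos.
\emph{J. Funct. Anal.} 270:3224--3261, 2016.

\bibitem[SVBO88]{SVBO88}
U.~Schulz, J.~Villain, E.~Br\'ezin, and H.~Orland.
Thermal fluctuations in some random field models.
\emph{J. Stat. Phys.} 51:1--27, 1988.

\bibitem[Tsa24]{Tsa24}
L.-C.~Tsai.
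Stochastic heat flow by moments.
arXiv preprint, 2024.

\end{thebibliography}

\end{document}
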